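\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{url}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{clm}[prop]{Claim}
\newtheorem{obs}[prop]{Observation}
\newtheorem{prob}[prop]{Problem}

\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}

\newcommand{\oo}{\omega}
\newcommand{\omg}{\omega_1}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\lex}{\vartriangleleft}

\title[Triangle-free graphs on the square of $\omega_1$]{Triangle-free graphs and $\Delta$-regressive colourings on the square of $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 03E02. Secondary 05C63, 03E05.}
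\keywords{Ordinal partition relations, triangle-free graphs, regressive colourings, Specker graphs}

\begin{document}

\begin{abstract}
  Hajnal showed in 1971 that the Continuum Hypothesis yields a triangle-free
  graph on the ordinal $\omega_1^2$ with no independent set of order type
  $\omega_1^2$. We construct such a graph in ZFC. Thus
  $\omega_1^2 \not\to (\omega_1^2,3)^2$ holds outright, which settles a problem
  of Erd\H{o}s and Hajnal. The main tool is a partial colouring, regressive with
  respect to the first difference of two reals, in which every triangle is
  monochromatic. The construction applies to $(\kappa^+)^2$ whenever
  $\kappa^{<\kappa}=\kappa$. It also shows that $\omega_1^3$ is the least ordinal
  $\gamma$ satisfying $\gamma\to(\omega_1^2,3)^2$.
\end{abstract}

\maketitle

\section{Introduction}

For ordinals $\gamma$ and $\eta$, the partition relation
\[
  \gamma\to(\eta,3)^2
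\]
says that every triangle-free graph on $\gamma$ has an independent set of order
type $\eta$. By the Erd\H{o}s--Dushnik--Miller theorem \cite{dushnik_miller}, it
holds when $\gamma=\eta$ is an infinite cardinal. Specker \cite{specker} proved
that
\[
  \oo^2\to(\oo^2,3)^2 \qquad\text{but}\qquad \oo^3\not\to(\oo^3,3)^2 .
\]
For the negative relation, one joins two increasing triples $(a_0,a_1,a_2)$ and
$(b_0,b_1,b_2)$ when
\[
  a_1<b_0<a_2<b_1 .
\]
The same graph works for longer tuples and for larger cardinals.

\begin{fact}
  If $\lambda$ is an infinite regular cardinal and $3\leq n<\oo$, then
  $\lambda^n\not\to(\lambda^n,3)^2$.
\end{fact}

Among the finite powers of $\omg$, this leaves only the square. Erd\H{o}s and
Hajnal asked whether $\omg^2\to(\omg^2,3)^2$ \cite{eh_unsolved}, and they proved
that $\omg^2\to(\eta,3)^2$ for every $\eta<\omg^2$ (see
\cite{eh_polarized,eh_ordinary}). Hajnal \cite{hajnal} obtained a negative
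answer from CH, and from GCH he obtained the corresponding result for all
successors of regular cardinals. The relation $\omg^2\not\to(\omg^2,3)^2$ was
later derived from a Suslin tree by Baumgartner \cite{baumgartner_uncountable},
from the stick principle by Takahashi \cite{takahashi}, and from
$\mathfrak d=\aleph_1$ by Larson \cite{larson}.

All of these hypotheses fail under $\mathrm{MA}_{\aleph_1}$. Moreover, the
similar relation $\omg\cdot\oo\to(\omg\cdot\oo,3)^2$ is independent of ZFC: it
fails under CH \cite{eh_ordinary} and holds under $\mathrm{MA}_{\aleph_1}$
\cite{baumgartner_remarks}. The remaining question has been whether
$\omg^2\to(\omg^2,3)^2$ is consistent, and in particular whether it follows from
Martin's Axiom with $2^{\aleph_0}=\aleph_2$. It is listed as Problem 1169 in
\cite{bloom}; see \cite{hajnal_larson} for background. Recently, Golshani
\cite{golshani} showed that the negative relation is compatible with
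$2^{\aleph_0}=\aleph_2$ and $\mathrm{MA}_{\aleph_1}$ for $\sigma$-centred posets.
We show that the negative relation needs no hypothesis at all.

\begin{thm} \label{main_thm}
  Suppose that $\kappa$ is an infinite cardinal with $\kappa^{<\kappa}=\kappa$,
  and let $\lambda=\kappa^+$. Then there are a triangle-free graph $G$ on the
  ordinal $\lambda^2$ and a colouring of the edges of $G$ with $\kappa$ colours
  such that every set of order type $\lambda^2$ spans edges of all colours.
\end{thm}

In particular, we obtain that
\begin{itemize}
  \item $\omg^2\not\to(\omg^2,3)^2$ is a theorem of ZFC;
  \item in ZFC, $\gamma\to(\omg^2,3)^2$ holds if and only if $\gamma\geq\omg^3$;
  \item CH implies $\oo_2^2\not\to(\oo_2^2,3)^2$, whatever the value of
  $2^{\aleph_1}$.
\end{itemize}

\medskip

Here is the plan of the proof. A pair $\alpha<\beta<\omg$ can be expanded to a
triple in countably many ways, so there are countably many copies of Specker's
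graph on the set of pairs. Every set of order type $\omg^2$ spans an edge of one
of them, but we cannot say in advance which one, and their union contains
triangles. We therefore need a way to make the three sides of any triangle
choose the same copy.

For this we use first differences, as do Lambie-Hanson and D.~T.~Soukup \cite{lhs}. For distinct
sequences $r$ and $s$ of the same length, let $\Delta(r,s)$ be the first place at
which they differ. A colouring is \emph{$\Delta$-regressive} if the colour of
$\{r,s\}$ is below $\Delta(r,s)$ whenever the latter is positive. In \cite{lhs},
this condition and a weakening of it are shown to force various monochromatic
subgraphs. Our construction has a similar feature. After coding the vertices by
sequences, we define a partial $\Delta$-regressive colouring in which
\emph{every} triangle is monochromatic. The colour of a pair then tells it which
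copy of Specker's graph to use.

Two other ingredients are borrowed. Reading information from the cell of a
stationary partition to which an ordinal belongs is a device from
Todor\v{c}evi\'{c}'s work on square bracket relations \cite{todorcevic}.
Interleaving two tuples by repeated use of elementarity is a standard argument;
our version is modelled on \cite[Section 3]{lh_growth} and on the double
reflection in \cite[Section 3]{lhs}.

\medskip

The $\Delta$-regressive colouring is defined in Section \ref{regressive_section},
and Theorem \ref{main_thm} is proved in Section \ref{graph_section}. In Section
\ref{remarks_section}, we compute the least $\gamma$ with
$\gamma\to(\lambda^2,3)^2$. Section \ref{problem_section} lists some questions.

Throughout, $\kappa$ is an infinite cardinal with $\kappa^{<\kappa}=\kappa$, so
$\kappa$ is regular, and $\lambda=\kappa^+$. The reader may take $\kappa=\oo$, in
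which case ``of size less than $\kappa$'' means finite and every limit ordinal
below $\lambda$ has cofinality $\kappa$. Products and powers in partition
relations are ordinal operations. We identify $\lambda^2$ with
$\lambda\times\lambda$, ordered lexicographically. For
$X\subseteq\lambda\times\lambda$, let $X_\alpha=\{\beta\mid(\alpha,\beta)\in X\}$,
and call $X$ \emph{large} if $|X_\alpha|=\lambda$ for $\lambda$ many $\alpha$.
The large sets are exactly the sets of order type $\lambda^2$, and a union of
fewer than $\lambda$ sets that are not large is not large. For sets of ordinals,
$A<B$ means that every element of $A$ is below every element of $B$. We write
$S^\lambda_\kappa$ for $\{\delta<\lambda\mid\cf(\delta)=\kappa\}$.

\section{Monochromatic triangles in a $\Delta$-regressive colouring}
\label{regressive_section}

We work with the vertex set
\[
  V=\{(\alpha,\beta)\mid \alpha+\kappa\leq\beta<\lambda\}.
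\]
If $X\subseteq\lambda\times\lambda$ is large, then so is $X\cap V$. It therefore
suffices to build our graph on $V$ and leave the other points of
$\lambda\times\lambda$ without neighbours. Fix the following objects.
\begin{itemize}
  \item For each $x=(\alpha,\beta)\in V$, a one-to-one enumeration
  $\langle x_i\mid i<\kappa\rangle$ of the closed interval $[\alpha,\beta]$, with
  $x_0=\alpha$ and $x_1=\beta$. We call $i$ the \emph{index} of $x_i$ in $x$.
  \item A function $h:\lambda\to\kappa\times\kappa\times\kappa$ that takes each
  value on a stationary subset of $S^\lambda_\kappa$. This exists because
  $S^\lambda_\kappa$ splits into $\kappa$ stationary sets.
  \item Pairwise distinct functions $t_x:\kappa\to 2$, for $x\in V$.
\end{itemize}
Since $\kappa^{<\kappa}=\kappa$, there are at most $\kappa$ triples of the form
\[
  \bigl(\{j<i\mid x_j<x_i\},\ h(x_i),\ t_x(i)\bigr),
\]
where $x\in V$ and $i<\kappa$. Fix an injection of the set of these triples into
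$\kappa$, and let $r_x(i)$ be the image of the triple displayed above. The
functions $r_x:\kappa\to\kappa$ are pairwise distinct. For $x\neq y$ in $V$, let
\[
  \Delta(x,y)=\min\{i<\kappa\mid r_x(i)\neq r_y(i)\},
\]
and write $x\lex y$ if $r_x$ lexicographically precedes $r_y$. We need two
properties of this coding.

\begin{obs} \label{coding_obs}
  Suppose that $x,y,z\in V$.
  \begin{enumerate}
    \item If $r_x\uhr m=r_y\uhr m$ and $i,j<m$, then $h(x_i)=h(y_i)$, and
    $x_i<x_j$ if and only if $y_i<y_j$.
    \item If $x\lex y\lex z$, then $\Delta(x,z)\leq\Delta(x,y)$ and
    $\Delta(x,z)\leq\Delta(y,z)$.
  \end{enumerate}
\end{obs}

\begin{proof}
  Clause (1) holds by the definition of $r_x$. For (2), the sequences extending
  a given initial segment form a convex set in the lexicographic order.
\end{proof}

\begin{dfn} \label{isolated_dfn}
  Suppose that $x\lex y$.
  \begin{enumerate}
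    \item The pair $(x,y)$ is \emph{monotone} if $x_i<y_i$ for all
    $i<\Delta(x,y)$. In this case, for $i<\Delta(x,y)$, let $I_i(x,y)$ be the
    closed interval $[x_i,y_i]$.
    \item An ordinal $n$ is an \emph{isolated index} of a monotone pair $(x,y)$
    if $2\leq n<\Delta(x,y)$ and $I_n(x,y)\cap I_i(x,y)=\emptyset$ for all $i<n$.
    \item $H$ is the graph on $V$ whose edges are the monotone pairs with
    exactly one isolated index. For an edge $(x,y)$ of $H$, this index is denoted
    by $n(x,y)$.
  \end{enumerate}
\end{dfn}

Thus $n(x,y)<\Delta(x,y)$ for every edge of $H$, so we have a $\Delta$-regressive
colouring of these edges.

\begin{prop} \label{triangle_prop}
  Suppose that $x\lex y\lex z$ form a triangle in $H$. Then
  \[
    n(x,y)=n(y,z)=n(x,z).
  \]
\end{prop}

\begin{proof}
  Let $n=n(x,z)$. By Observation \ref{coding_obs}(2), $n$ is less than both
  $\Delta(x,y)$ and $\Delta(y,z)$. Monotonicity gives $x_i<y_i<z_i$ for all
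  $i\leq n$, and hence
  \[
    I_i(x,y)\subseteq I_i(x,z) \qquad\text{and}\qquad I_i(y,z)\subseteq I_i(x,z).
  \]
  Since $I_n(x,z)$ is disjoint from $I_i(x,z)$ for all $i<n$, it follows that $n$
  is an isolated index of both $(x,y)$ and $(y,z)$. Each of these pairs has only
  one isolated index.
\end{proof}

We will not be able to prescribe the value of $n(x,y)$ inside a large set. We
will, however, be able to prescribe a label that is read off from it.

\begin{dfn}
  For $x\in V$ and $2\leq n<\kappa$, let
  \[
    x^+(n)=\min\{x_i\mid i<n \text{ and } x_i>x_n\}
    \qquad\text{and}\qquad
    \ell(x,n)=h(x^+(n)).
  \]
  The minimum exists because $x_1>x_n$.
\end{dfn}

By Observation \ref{coding_obs}(1), the index of $x^+(n)$ in $x$ and the value of
$h$ at $x^+(n)$ both depend only on $r_x\uhr(n+1)$. Therefore
\begin{equation} \label{label_eq}
  r_x\uhr(n+1)=r_y\uhr(n+1) \quad\Longrightarrow\quad \ell(x,n)=\ell(y,n).
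\end{equation}

\section{A triangle-free graph with no large independent set}
\label{graph_section}

\begin{dfn} \label{graph_dfn}
  Suppose that $x\lex y$ form an edge of $H$, and let
  $\ell(x,n(x,y))=(b,c,k)$. We make $\{x,y\}$ an edge of $G$ if
  \begin{equation} \label{specker_eq}
    x_b<y_0<x_c<y_b ,
  \end{equation}
  and in this case we give it the colour $k$. The graph $G$ has no other edges.
\end{dfn}

\begin{prop} \label{triangle_free_prop}
  The graph $G$ is triangle-free.
\end{prop}

\begin{proof}
  Suppose that $x\lex y\lex z$ form a triangle in $G$. By Proposition
  \ref{triangle_prop}, its three edges have the same isolated index $n$. As
  $n<\Delta(x,y)$, \eqref{label_eq} gives $\ell(x,n)=\ell(y,n)$. Hence all three
  edges satisfy \eqref{specker_eq} with the same $b$ and $c$. The edges
  $\{y,z\}$, $\{x,z\}$ and $\{x,y\}$ now give, in turn,
  \[
    y_b<z_0,\qquad z_0<x_c,\qquad x_c<y_b,
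  \]
  which is impossible.
\end{proof}

The following theorem completes the proof of Theorem \ref{main_thm}.

\begin{thm} \label{edge_thm}
  Suppose that $X\subseteq V$ is large and $k<\kappa$. Then $X$ spans an edge of
  $G$ of colour $k$.
\end{thm}

\begin{proof}
  Let $\theta$ be a sufficiently large regular cardinal. Fix a continuous
  $\in$-increasing chain $\langle M_\xi\mid\xi<\lambda\rangle$ of elementary
  submodels of $H(\theta)$, each of size $\kappa$, such that
  $\kappa+1\subseteq M_0$ and $M_0$ contains $X$ and the maps
  $x\mapsto\langle x_i\mid i<\kappa\rangle$ and $x\mapsto r_x$. Since
  $\kappa^{<\kappa}=\kappa$, every bounded subset of $\kappa$ and every sequence
  in ${}^{<\kappa}\kappa$ belongs to $M_0$. Let
  \[
    \delta_0=M_0\cap\lambda \qquad\text{and}\qquad
    C=\{M_\xi\cap\lambda\mid\xi<\lambda\}\cap S^\lambda_\kappa .
  \]
  For each $\tau\in\kappa\times\kappa\times\kappa$, the set
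  \[
    S_\tau=\{\delta\in C\mid \sup(C\cap\delta)=\delta \text{ and } h(\delta)=\tau\}
  \]
  is stationary. Choose $\alpha\geq\delta_0$ with $|X_\alpha|=\lambda$. Then
  choose $\delta^*\in S^\lambda_\kappa$ above $\alpha$ such that every $S_\tau$ is
  unbounded in $\delta^*$.

  We first cut the interval enumerated by a vertex into five pieces.

  \begin{clm} \label{cut_clm}
    Suppose that $x=(\alpha,\beta)\in V$ and $\beta\geq\delta^*$. Then there are
    $\delta_1<\delta_2<\delta_3<\delta_4$ in $C\cap(\alpha,\delta^*)$, with
    respective indices $i_1,i_2,i_3,i_4$ in $x$, such that
    \begin{enumerate}[\upshape(a)]
      \item every ordinal in $[\delta_2,\delta_3)$ has index greater than $i_1$;
      \item every ordinal in $[\delta_3,\delta_4)$ has index greater than $i_4$;
      \item $h(\delta_4)=(i_1,i_2,k)$.
    \end{enumerate}
  \end{clm}

  \begin{proof}
    We choose the ordinals in the order $\delta_1,\delta_2,\delta_4,\delta_3$.
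    Take any $\delta_1\in C\cap(\alpha,\delta^*)$. The set
    $\{x_i\mid i\leq i_1\}\cap\delta^*$ contains $\delta_1$ and has size less than
    $\kappa=\cf(\delta^*)$, so we can take $\delta_2\in C\cap\delta^*$ above all
    of its elements. This ensures (a). Next, take
    $\delta_4\in S_{(i_1,i_2,k)}\cap(\delta_2,\delta^*)$, which gives (c). The set
    $\{x_i\mid i\leq i_4\}\cap\delta_4$ has size less than $\kappa=\cf(\delta_4)$,
    and $C$ is unbounded in $\delta_4$. We can therefore take
    $\delta_3\in C\cap(\delta_2,\delta_4)$ above all elements of this set, which
    gives (b).
  \end{proof}

  Apply the claim to each $x=(\alpha,\beta)\in X$ with $\beta\geq\delta^*$, and
  record the data
  \[
    (\delta_1,\dots,\delta_4),\qquad (i_1,\dots,i_4),\qquad
    r_x\uhr(\max\{i_1,\dots,i_4\}+1).
  \]
  There are $\lambda$ such vertices and only $\kappa$ possibilities for the data.
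  Fix two of these vertices $x\lex y$ with the same data, and let
  $m=\Delta(x,y)$. Then $i_1,\dots,i_4<m$. Put $\delta_5=\lambda$ and, for $p<5$,
  let
  \[
    A_p=\{i<m\mid \delta_p\leq x_i<\delta_{p+1}\}.
  \]
  These sets partition $m$. We have $0\in A_0$, $1\in A_4$, and $i_p\in A_p$ for
  $1\leq p\leq4$. Since $x_{i_p}=\delta_p=y_{i_p}$ for $1\leq p\leq 4$ and
  $x_0=y_0=\alpha$, Observation \ref{coding_obs}(1) shows that $y$ determines the
  same partition:
  \[
    A_p=\{i<m\mid \delta_p\leq y_i<\delta_{p+1}\}.
  \]

  Write $b=i_1$, $c=i_2$ and $n=\min A_3$. Then $2\leq n<m$, and (a) gives
  \begin{equation} \label{b_eq}
    b<\min A_2 .
  \end{equation}
  The ordinal $x_n$ lies in $[\delta_3,\delta_4)$, and no ordinal of smaller index
  does. By (b), the index of $\delta_4$ is less than $n$. Thus $x^+(n)=\delta_4$,
  and (c) gives
  \begin{equation} \label{value_eq}
    \ell(x,n)=(b,c,k).
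  \end{equation}

  We now use elementarity to move the five pieces. Let
  \[
    Y^0=\{u\in X\mid r_u\uhr(m+1)=r_x\uhr(m+1)\},\qquad
    Y^1=\{v\in X\mid r_v\uhr(m+1)=r_y\uhr(m+1)\}.
  \]
  The sets $Y^0$, $Y^1$ and $A_0,\dots,A_4$ all belong to $M_0$. In what follows,
  an \emph{interval} is a set $[\gamma,\gamma']$ with $\gamma\leq\gamma'<\lambda$.
  For $e<2$, we define when a sequence of at most five intervals is
  \emph{$e$-good} by downward recursion on its length.
  \begin{itemize}
    \item $\langle J_0,\dots,J_4\rangle$ is $e$-good if there is $w\in Y^e$ with
    $\{w_i\mid i\in A_p\}\subseteq J_p$ for all $p<5$.
    \item For $p<5$, $\langle J_q\mid q<p\rangle$ is $e$-good if, for every
    $\gamma<\lambda$, there is an interval $J$ with $\min J>\gamma$ such that
    $\langle J_q\mid q<p\rangle^\frown\langle J\rangle$ is $e$-good.
  \end{itemize}

  \begin{clm} \label{good_clm}
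    The empty sequence is both $0$-good and $1$-good.
  \end{clm}

  \begin{proof}
    Let $w=x$ if $e=0$ and $w=y$ if $e=1$, so that $w\in Y^e$. For $p<5$, let
    $J_p$ be the smallest interval containing $\{w_i\mid i\in A_p\}$. Since
    $|A_p|<\kappa\leq\cf(\delta_{p+1})$, we have
    $J_p\subseteq[\delta_p,\delta_{p+1})$. We show by downward induction on
    $p\leq5$ that $\langle J_q\mid q<p\rangle$ is $e$-good. For $p=5$, this is
    witnessed by $w$.

    Suppose that $p<5$ and that $\langle J_q\mid q\leq p\rangle$ is $e$-good, but
    $\langle J_q\mid q<p\rangle$ is not. Let $M$ be a model in our chain with
    $M\cap\lambda=\delta_p$. The endpoints of the intervals $J_q$, for $q<p$, are
    below $\delta_p$, so $\langle J_q\mid q<p\rangle\in M$. By elementarity, there
    is $\gamma<\delta_p$ such that no interval $J$ with $\min J>\gamma$ extends
    this sequence to an $e$-good one. But $J_p$ is such an interval.
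  \end{proof}

  By Claim \ref{good_clm}, we can choose ten intervals
  \begin{equation} \label{order_eq}
    U_0<U_1<W_0<U_2<W_1<W_2<U_3<W_3<U_4<W_4
  \end{equation}
  one at a time, from left to right, so that at each step the sequence of
  intervals $U_p$ chosen so far is $0$-good and the sequence of intervals $W_p$
  chosen so far is $1$-good. At the end we obtain $u\in Y^0$ and $v\in Y^1$ such
  that
  \[
    u_i\in U_p \quad\text{and}\quad v_i\in W_p
    \qquad\text{whenever } p<5 \text{ and } i\in A_p .
  \]
  By the definition of $Y^0$ and $Y^1$, we have $u\lex v$ and $\Delta(u,v)=m$.
  Since $U_p<W_p$ for all $p<5$, the pair $(u,v)$ is monotone. For $i<m$, write
  $I_i$ for $I_i(u,v)=[u_i,v_i]$.

  \begin{clm}
    The only isolated index of $(u,v)$ is $n$.
  \end{clm}

  \begin{proof}
    By \eqref{order_eq}, if $i\in A_0\cup A_1\cup A_2$, then $I_i<U_3$, and if
    $i\in A_4$, then $W_3<I_i$. In both cases $I_i$ is disjoint from $I_n$. As
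    $n=\min A_3$, it follows that $n$ is isolated.

    Now suppose that $2\leq i<m$ and $i\neq n$. We find $j<i$ such that $I_j$
    meets $I_i$. Note that any two indices from the same $A_p$ have intersecting
    intervals, as both intervals contain $\min W_p$.
    \begin{itemize}
      \item If $i\in A_0$, take $j=0$.
      \item If $i\in A_1$, take $j=0$. Indeed, $U_1<W_0<W_1$, so $v_0\in I_i$.
      \item If $i\in A_2$, take $j=b$, which is less than $i$ by \eqref{b_eq}.
      Indeed, $U_2<W_1<W_2$, so $v_b\in I_i$.
      \item If $i\in A_3$, take $j=n$.
      \item If $i\in A_4$, take $j=1$.
    \end{itemize}
    Hence $i$ is not isolated.
  \end{proof}

  Thus $\{u,v\}$ is an edge of $H$, and $n(u,v)=n$. Since
  $r_u\uhr(m+1)=r_x\uhr(m+1)$ and $n<m$, \eqref{label_eq} and \eqref{value_eq}
  give $\ell(u,n)=(b,c,k)$. Finally, $u_b\in U_1$, $v_0\in W_0$, $u_c\in U_2$ and
  $v_b\in W_1$, so \eqref{order_eq} yields
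  \[
    u_b<v_0<u_c<v_b .
  \]
  Therefore $\{u,v\}\subseteq X$ is an edge of $G$ of colour $k$.
\end{proof}

Since $\oo^{<\oo}=\oo$, the case $\kappa=\oo$ of Theorem \ref{main_thm} answers
the question of Erd\H{o}s and Hajnal.

\begin{cor} \label{zfc_cor}
  $\omg^2\not\to(\omg^2,3)^2$.
\end{cor}

\section{Further remarks on ordinal Ramsey numbers}
\label{remarks_section}

Corollary \ref{zfc_cor} is sharp on the right-hand side of the arrow, by the
theorem of Erd\H{o}s and Hajnal that $\omg^2\to(\eta,3)^2$ for all
$\eta<\omg^2$. We can also say exactly how far the left-hand side can be
increased. The positive half of the next result is classical (compare
\cite{eh_ordinary}), and we include its short proof.

\begin{cor}
  An ordinal $\gamma$ satisfies $\gamma\to(\lambda^2,3)^2$ if and only if
  $\gamma\geq\lambda^3$.
\end{cor}

\begin{proof}
  Suppose first that $\gamma<\lambda^3$. We may assume that
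  $\gamma=\lambda^2\cdot\mu$ for some $\mu<\lambda$. Split $\gamma$ into $\mu$
  consecutive blocks of type $\lambda^2$, put a copy of $G$ on each block, and add
  no other edges. The resulting graph is triangle-free, and an independent set
  meets each block in order type less than $\lambda^2$. A sum of fewer than
  $\lambda$ such ordinals is less than $\lambda^2$.

  Conversely, consider a triangle-free graph on $\lambda^3$, and split
  $\lambda^3$ into consecutive blocks $\langle B_\xi\mid\xi<\lambda\rangle$ of
  type $\lambda^2$. The neighbourhood of a vertex is independent, so we may assume
  that no neighbourhood is large in any block. Then no block is covered by fewer
  than $\lambda$ vertices together with their neighbourhoods. By a recursion of
  length $\lambda$ that visits each block $\lambda$ times, we obtain an
  independent set with $\lambda$ points in each block. Its order type is at least
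  $\lambda^2$.
\end{proof}

The proofs in Section \ref{graph_section} show that the colouring
$(x,y)\mapsto\ell(x,n(x,y))$ of the edges of $H$ takes $\kappa$ many values on
every large set, although it is constant on every triangle of $H$. Nothing of
this kind can happen on $\lambda$ itself.

\begin{obs}
  Suppose that $H_0$ and $H_1$ are graphs on $\lambda$, neither of which has an
  independent set of size $\lambda$. Then some triangle has two edges in $H_0$ and
  one in $H_1$.
\end{obs}

\begin{proof}
  Some vertex has $\lambda$ neighbours in $H_0$, since otherwise we could build an
  $H_0$-independent set of size $\lambda$ by recursion. Two of these neighbours
  are joined in $H_1$.
\end{proof}

This argument does not apply to $\lambda^2$. If $x=(\alpha,\beta)$ and $y$ are
joined in $G$, then $y_0<\beta$ by \eqref{specker_eq}, so the neighbourhood of
$x$ is never large.

\section{Open problems}
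\label{problem_section}

The assumption $\kappa^{<\kappa}=\kappa$ was used to bound the number of initial
segments of the codes $r_x$. We do not know whether it can be removed when
$\kappa$ is uncountable. The first case is the following; by Theorem
\ref{main_thm}, a model of the positive relation must violate CH.

\begin{prob}
  Is $\oo_2^2\not\to(\oo_2^2,3)^2$ a theorem of ZFC?
\end{prob}

The regularity of $\kappa$ was also used, in the choice of $\delta_2$ and
$\delta_3$ in Claim \ref{cut_clm}.

\begin{prob}
  Suppose that $\mu$ is a singular strong limit cardinal. Does it follow that
  $(\mu^+)^2\not\to((\mu^+)^2,3)^2$?
\end{prob}

Finally, Specker's graph has well-known variants without short odd cycles, but
our proof of Proposition \ref{triangle_prop} applies only to triangles.

\begin{prob}
  Is there, in ZFC, a graph on $\omg^2$ with no cycles of length $3$ or $5$ and no
  independent set of order type $\omg^2$?
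\end{prob}

\end{document}
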